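\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}

\title{CRYSTALLIZATION IN FOUR, EIGHT AND TWENTY-FOUR DIMENSIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The crystallization problem asks whether identical particles, interacting through a radial pair potential, have least energy when they form a periodic pattern. The expected pattern in four dimensions is the lattice $D_4$, whose shortest vectors solve the kissing problem.

We prove that $D_4$ is the ground state in ${\bf R}^4$ for every potential with a sufficiently narrow well and a small tail, including the Lennard-Jones and Morse potentials with large exponents. The same holds for $E_8$ in ${\bf R}^8$ and for the Leech lattice in ${\bf R}^{24}$. The proof is based on the uniqueness and rigidity of the optimal kissing arrangements.
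\end{abstract}

\section{Introduction}

Let $k(n)$ be the {\it kissing number} of ${\bf R}^n$, the largest number of nonoverlapping unit balls that touch a given one. Levenshtein \cite{Lev} and Odlyzko and Sloane \cite{OdS} found $k(8)=240$ and $k(24)=196560$ in 1979, and Musin \cite{Mus} proved $k(4)=24$. These values are attained by the shortest vectors of $E_8$, the Leech lattice and $D_4$. In each case there is no other optimal arrangement. This was shown by Bannai and Sloane \cite{BS} for $n=8,24$, and by de Laat, Leijenhorst and de Muinck Keizer \cite{LLM} for $n=4$.

The kissing problem is local. One would like to know whether the best local arrangement forces the corresponding lattice globally. For hard balls this is the packing problem, solved for $n=8,24$ in \cite{Via,CKMRV1} and open for $n=4$. For particles that attract each other it is the {\it crystallization problem} (see \cite{BL} for a survey). Here a potential $V$ is given, and one minimizes
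$$E(X)=\sum_{\{x,y\}\subset X}V(|x-y|)$$
over all sets $X\subset{\bf R}^n$ of $N$ points. No periodicity is assumed and the density is not prescribed. The standard examples are the Lennard-Jones and Morse potentials
$$V(r)=r^{-2m}-2r^{-m},\qquad V(r)=e^{-2m(r-1)}-2e^{-m(r-1)}.\eqno(1.1)$$

In the plane, Heitmann and Radin \cite{HR} solved the problem for sticky disks in 1980. In 2006 Theil \cite{Th} proved that the triangular lattice is the ground state for a class of long-range potentials with a narrow well. In three dimensions twelve balls can touch a central ball in infinitely many ways, and Flatley and Theil \cite{FT} obtained the face-centered cubic lattice after adding a three-body term.

For $n=8,24$, Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV2} proved that $E_8$ and the Leech lattice minimize, at fixed density, the energy of every completely monotonic function of squared distance. Such potentials are purely repulsive, so this theorem does not apply to $(1.1)$. For $n=4$ we know of no earlier crystallization theorem for a long-range pair potential.

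In this paper we solve the crystallization problem in dimensions 4, 8 and 24 for the potentials $(1.1)$ with large $m$, and for a wide class of similar ones. We determine the least energy per particle and the order of the correction to it. We show that the lattice is the only periodic minimizer and that almost every particle of a finite minimizer has a lattice neighborhood. For hard balls with a short-range attraction we also show that the orientation of the lattice persists over macroscopic regions.

This falls short of the packing problem in ${\bf R}^4$, which we do not solve: our argument needs the attraction. Also, the lower bound on $m$ comes from a compactness argument and is not explicit.

The paper is organized as follows. Section 2 states the main theorem and derives the energy asymptotics from Lemma A and Lemma B. Section 3 studies nearly optimal kissing arrangements. Section 4 joins them into pieces of the lattice. Section 5 proves Lemmas A and B. Section 6 describes the minimizers.

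\medskip

\noindent{\bf Attribution.} The general plan is Theil's \cite{Th}: separate the particles, count the short bonds, and transfer the long-range energy to the short bonds by a rigidity estimate. The proof of Lemma A is his argument. Lemma 1 is a form of the jamming results of Cohn, Jiao, Kumar and Torquato \cite{CJKT}, and its proof starts from their hexagon argument.

\section{The Main Theorem}

From now on $n\in\{4,8,24\}$, $k=k(n)$ and $p=3n+8$. By $\Lambda$ we denote $D_4$, $E_8$ or the Leech lattice, scaled to have minimal distance 1, and by $R$ the set of its $k$ shortest vectors. The letters $c,C$ and the $O(\cdot)$ notation stand for positive constants that depend only on $n$, unless other parameters are shown. The number $\delta>0$ is always assumed to be small enough in terms of $n$. We write $B(x,t)$ for a closed ball, and $B(t)=B(0,t)$.

\begin{defn}
A function $V:(0,\infty)\to{\bf R}\cup\{+\infty\}$ is a {\em $\delta$-well} if for some $\eta\in(0,\delta]$ the following hold.

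\noindent{\rm (V1)} $V\ge-1=V(1)$, and $V(r)\ge1/\delta$ for $r\le1-\delta$.

\noindent{\rm (V2)} On $[1+\delta,\infty)$, $V$ is of class $C^2$ and $|V|+|V'|+|V''|\le\delta\eta\, r^{-p}$.

\noindent{\rm (V3)} At least one of two conditions is satisfied:

{\rm (a)} $V(r)\ge-1+(r-1)^2$ for $|r-1|\le\delta$, and on $[1-\eta,1+\eta]$ the function $V$ is of class $C^2$ with $V''\ge1$ {\rm (a smooth well)};

{\rm (b)} $V(r)\ge-1+|r-1|$ for $|r-1|\le\delta$ {\rm (a sharp well)}.
\end{defn}

For fixed $\delta$ and all large $m$, both potentials $(1.1)$ are smooth $\delta$-wells with $\eta=1/(4m)$. The hard ball potential, equal to $+\infty$ for $r<1$ and to $-r^{-m}$ for $r\ge1$, is a sharp $\delta$-well for large $m$. So is its limit as $m\to\infty$, the sticky ball potential.

A set $X$ is {\it separated} if all its distances exceed $1-\delta$. In a separated set, two points at distance at most $1+\delta$ are {\it neighbors} and form a {\it bond}. A point is {\it regular} if it has $k$ neighbors. We denote by $D=D(X)$ the number of points that are not regular. Given $\rho$ with $|\rho-1|\le\delta$, we define the {\it strain} of a bond $b=xy$ and the total squared strain by
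$$s(b):=|x-y|-\rho,\qquad S=S(X):=\sum_b s(b)^2 .$$

\medskip

\noindent{\bf Lemma A.} {\em Let $V$ be a $\delta$-well. Every finite set $X$ has a separated subset $X'$ with
$$E(X)\ge E(X')+|X\setminus X'|.$$}

\noindent{\bf Lemma B.} {\em Let $V$ be a $\delta$-well. There is $\rho$ with $|\rho-1|\le\delta$ such that
$$e:=\frac12\sum_{v\in\Lambda\setminus\{0\}}V(\rho|v|)<0,$$
and every separated set $X$ of $N$ points satisfies
$$E(X)\ge eN+\frac{S+D}{4},\qquad D\ge cN^{1-1/n}.$$
For a sharp well $\rho=1$, and the term $\frac14\sum_b|s(b)|$ may be added to the right side of the first inequality.}

\medskip

Both lemmas are proved in Section 5.

Let $E(N)$ be the infimum of $E(X)$ over all sets of $N$ points. We call such a set a {\it ground state} if $E(X)<E(N)+1$; this includes every exact minimizer. A {\it periodic configuration} $Y$ is a union of finitely many translates of a lattice. Its energy per point is the limit of $E(Y\cap B(t))/|Y\cap B(t)|$ as $t\to\infty$.

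\medskip

\noindent{\bf Main Theorem.} {\em Let $n\in\{4,8,24\}$. There is $\delta_0>0$ such that for every $\delta$-well $V$ with $\delta\le\delta_0$, and for $\rho,e$ as in Lemma B, the following hold.

\smallskip
\noindent $(i)$ $\;eN+cN^{1-1/n}\le E(N)\le eN+CN^{1-1/n}$ for all $N\ge1$.

\smallskip
\noindent $(ii)$ Every periodic configuration has energy per point at least $e$. Equality holds only for isometric copies of $\rho\Lambda$.

\smallskip
\noindent $(iii)$ Let $r\ge1$, $\varepsilon>0$, and let $X$ be a ground state of $N$ points. For all but $C(r,\varepsilon)N^{1-1/n}$ points $x\in X$ there is an isometric copy $\Lambda_x\ni x$ of $\rho\Lambda$ such that, in $B(x,r)$, each point of either of the sets $X,\Lambda_x$ is within $\varepsilon$ of the other set.

\smallskip
\noindent $(iv)$ Suppose the well is sharp. For every $\varepsilon>0$ there is $\kappa>0$ such that, for large $N$, all but $\varepsilon N$ points of a ground state can be divided into sets $Z$ with these properties: $|Z|\ge\kappa N$; $Z$ is connected by bonds; and there is $A_Z\in O(n)$ such that every $x\in Z$ is regular, with its neighbors within $\varepsilon$ of $x+A_ZR$.}

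\begin{proof}[Proof of $(i)$.]
Let $|X|=N$, take $X'$ from Lemma A, and put $N'=|X'|$. Since $e<0$, Lemma B gives
$$E(X)\ge eN+\frac c4(N')^{1-1/n}+(N-N').$$
One of $N'$ and $N-N'$ is at least $N/2$, which gives the lower bound.

For the upper bound let $X$ consist of $N$ points of $\rho\Lambda$ nearest to the origin, and let $t\le CN^{1/n}$ be their largest norm. Then
$$E(X)-eN=-\frac12\sum_{x\in X}\;\sum_{y\in\rho\Lambda\setminus X}V(|x-y|)\le C\sum_{x\in X}(1+t-|x|)^{n-p}\le CN^{1-1/n}.$$
\end{proof}

Parts $(ii)$--$(iv)$ are proved in Section 6.

\section{Kissing arrangements}

\noindent{\bf 3-A. Known facts.} A {\it kissing arrangement} is a set of unit vectors with pairwise inner products at most $1/2$. We use the following results.

\medskip

\noindent(K1) {\em A kissing arrangement in ${\bf R}^n$ has at most $k$ points. If it has $k$ points, it equals $AR$ for some $A\in O(n)$} \cite{Mus,LLM,Lev,OdS,BS}.

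\medskip

The other facts are standard properties of the three lattices \cite{CS}. By $\Aut\Lambda$ we mean the finite group of orthogonal maps preserving $\Lambda$.

\medskip

\noindent(K2) {\em $R$ generates $\Lambda$, and $\Aut\Lambda$ is transitive on $R$. Squared lengths in $\Lambda$ belong to $\frac12{\bf Z}$. The covering radius of $\Lambda$ is $1/\sqrt2$. The inner products in $R$ are $0,\pm\frac12,\pm1$, and for $n=24$ also $\pm\frac14$.}

\medskip

\noindent(K3) {\em For $u\in R$ the set $R_u:=\{u\}\cup\{v\in R:u\cdot v=\frac12\}$ spans ${\bf R}^n$. An orthogonal map that fixes $u$ and preserves $R_u$ sends $R$ either to $R$ or to its mirror image in the hyperplane $u^\perp$.}

\medskip

Indeed, for $n=4,8$ these maps form the groups of the cube and of the $E_7$ root system, which are the stabilizers of $u$ in $\Aut\Lambda$. For $n=24$ they form the group $2\times Co_2$. Here $Co_2$ is the stabilizer of $u$, and the extra involution acts as $-1$ on $u^\perp$.

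\medskip

\noindent(K4) {\em If $x,y\in R$ are orthogonal, then $x+y$ is the sum of an unordered pair of elements of $R$ in $3$, $7$ or $23$ ways, for $n=4,8,24$ respectively. For $n=24$ the set $R$ is a spherical $11$-design and contains a scaled copy of the $E_8$ root system.}

\medskip

\noindent{\bf 3-B. Infinitesimal rigidity.} An {\it edge} of $\Lambda$ is a pair $ab$ of lattice points with $|a-b|=1$. For a vector field $f$ on a subset of $\Lambda$ put
$$\epsilon_f(ab):=(f(a)-f(b))\cdot(a-b).$$

\begin{lemma}
Let $f:\{0\}\cup R\to{\bf R}^n$ satisfy $\epsilon_f=0$ on all edges within this set. Then $f(x)=f(0)+Tx$ for a skew-symmetric matrix $T$.
\end{lemma}

\begin{proof}
For $x,y\in R$ put $x'=f(x)-f(0)$ and $\beta(x,y)=x'\cdot y+x\cdot y'$. The hypothesis says that $\beta(x,x)=0$, and that $\beta(x,y)=0$ if $x\cdot y=\frac12$. Note that for $z\in R$
$$\sum c_ix_i=0\quad\Longrightarrow\quad\Bigl(\sum c_ix_i'\Bigr)\cdot z=\sum c_i\beta(x_i,z).\eqno(3.1)$$
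It is enough to prove $\beta\equiv0$. Then $(3.1)$ shows that $x\mapsto x'$ is linear, and $\beta\equiv0$ says that this map is skew-symmetric.

{\bf (1)} Any two elements of $R$ with inner product $\pm\frac12$ or $\pm1$ lie in a regular hexagon contained in $R$. Let $a_x$ be the component of $x'$ along the oriented circle through this hexagon. For two of its vertices at angle $\alpha$ we have $\beta(x,y)=(a_x-a_y)\sin\alpha$. So $a_x$ is the same at consecutive vertices, and $\beta$ vanishes on the hexagon.

{\bf (2)} Let $x_1\cdot y_1=0$. By (K4) there are three different decompositions $x_1+y_1=x_2+y_2=x_3+y_3$. Vectors from different pairs have inner product $\frac12$, because, for instance, $x_2\cdot(x_1+y_1)=1$. Put $d=x_1'+y_1'-x_2'-y_2'$. By $(3.1)$,
$$d\cdot x_3=d\cdot y_3=0,\qquad d\cdot x_1=d\cdot y_1=\beta(x_1,y_1).$$
Since $x_1+y_1=x_3+y_3$, we get $\beta(x_1,y_1)=0$. This finishes the proof for $n=4,8$.

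{\bf (3)} Let $n=24$. Suppose $x=y+z$ with $x,y,z\in R$, and put $d=x'-y'-z'$. By $(3.1)$ and the previous steps, $d\cdot w=0$ for every $w\in R$ with $w\cdot y,\,w\cdot z\in\frac12{\bf Z}$. In particular, $d$ is orthogonal to $y$ and $z$. The polynomial
$$P(w)=\Bigl((w\cdot y)^2-\frac1{16}\Bigr)\Bigl((w\cdot z)^2-\frac1{16}\Bigr)(w\cdot d)^2$$
therefore vanishes on $R$. As $R$ is an 11-design, the mean of $P$ over the sphere is zero. Since $y\cdot z=-\frac12$, this mean equals
$$\frac{|d|^2}{24}\Bigl(\frac3{1456}-\frac1{208}+\frac1{256}\Bigr),$$
and the bracket is positive. Hence $d=0$, and $\beta(x,w)=\beta(y,w)+\beta(z,w)$ for all $w\in R$.

Now fix $x,w\in R$. By (K2) and (K4), $x$ lies in a copy $\Phi\subset R$ of the $E_8$ root system. The function $\beta(\cdot,w)$ is additive on $\Phi$, so by induction on the height of a root it is linear there. It vanishes on the roots in the kernel of the homomorphism $v\mapsto4v\cdot w\bmod2$. These roots form a system of type $E_8$, $D_8$ or $E_7+A_1$, which has rank 8. Thus $\beta(x,w)=0$.
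\end{proof}

\noindent{\bf 3-C. Stars.} In the rest of this section and in Section 4, $X$ is a finite separated set and $|\rho-1|\le\delta$. The {\it star} of a point consists of the point and its neighbors. By compactness, (K1) has two consequences.

First, there is $\gamma=\gamma(n)>0$ such that, for $\delta\le\gamma$, no point of $X$ has $k+1$ other points within distance $1+\gamma$. In particular,
$$\mbox{\em every other point within $1+\gamma$ of a regular point is its neighbor.}\eqno(3.2)$$
Second, the neighbors of a regular point $x$ are within $o(1)$ of $x+AR$ for some $A\in O(n)$, uniformly as $\delta\to0$.

We call a point $x$ {\it interior} if all points of its star are regular. Let $\sigma(x)$ be the maximum of $|s(b)|$ over the bonds within this star. Clearly, $\sigma(x)\le2\delta$.

\begin{lemma}
Let $x$ be interior. There are $A_x\in O(n)$ and a bijection $\phi$ from $R$ to the neighbors of $x$ such that
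$$|\phi(v)-x-\rho A_xv|\le C\sigma(x)\quad\mbox{for all }v\in R.$$
If $v\cdot v'=\frac12$, then $\phi(v)$ and $\phi(v')$ are neighbors.
\end{lemma}

\begin{proof}
Take the bijection $\phi$ given by compactness. The last assertion follows from $(3.2)$. Choose $A_x$ to minimize $\sum_v|\phi(v)-x-\rho A_xv|^2$, and put
$$f(v)=A_x^{-1}(\phi(v)-x)-\rho v,\qquad f(0)=0.$$
Then $\|f\|:=\max|f(v)|=o(1)$. By minimality, $\sum f(v)\cdot Tv=0$ for all skew-symmetric $T$. On the space of fields with this property and $f(0)=0$, the maximum of $|\epsilon_f|$ is a norm by Lemma 1.

Each edge within $\{0\}\cup R$ corresponds to a bond, whose strain is $\epsilon_f+O(\|f\|^2)$. Therefore $\|f\|\le C\sigma(x)+C\|f\|^2$, and so $\|f\|\le C\sigma(x)$.
\end{proof}

\noindent{\bf 3-D. Boundary points.}

\begin{lemma}
If $|X|=N$, then $D(X)\ge cN^{1-1/n}$.
\end{lemma}

\begin{proof}
No point can be added to the kissing arrangement $R$. So every unit vector has inner product greater than $\frac12$ with some element of $R$, and by compactness at least $\frac12+c$. It follows that the unit sphere around a regular point is covered by the open unit balls around its neighbors.

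Let $\Omega$ be the union of the unit balls centered at $X$. Its boundary lies on the spheres around the $D$ points that are not regular, so it has area at most $CD$. Its volume is at least $cN$, since $X$ is separated. The isoperimetric inequality gives the result.
\end{proof}

\section{Lattice charts}

\noindent{\bf 4-A. Adjacent stars.} For $A,B\in O(n)$ let $d(A,B)$ be the minimum of the operator norm $\|Ag-B\|$ over $g\in\Aut\Lambda$. This is a metric on $O(n)/\Aut\Lambda$.

\begin{lemma}
If $x,y$ are interior points and neighbors, then
$$d(A_x,A_y)\le C(\sigma(x)+\sigma(y)).$$
\end{lemma}

\begin{proof}
Put $\sigma=\sigma(x)+\sigma(y)$. Assume that $x=0$, $A_x=I$, and $y=\rho u+O(\sigma)$ with $u\in R$. By Lemma 2, $y$ has neighbors at $x$ and at the points $\phi(v)$ with $v\cdot u=\frac12$. The vectors from $y$ to these points are within $O(\sigma)$ of the elements of $\rho R_{-u}$.

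Multiply $A_y$ on the right by an element of $\Aut\Lambda$ so that $x$ corresponds to $-u$ in the star of $y$. Then $A_y$ permutes $R_{-u}$ up to an error $O(\sigma)$, and fixes $-u$ up to the same error. Inner products in $R$ take finitely many values, so the permutation preserves them exactly. As $R_{-u}$ spans ${\bf R}^n$, the permutation is induced by an orthogonal map $G$, and $\|A_y-G\|\le C\sigma$.

If $GR=R$, the lemma follows. Otherwise, by (K3), $n=24$ and $GR$ is the mirror image of $R$ in $u^\perp$. Take $v\in R$ with $v\cdot u=\frac14$. Its mirror image is $v-u/2$, so $y$ has a neighbor near $\rho(v+u/2)$. But $x$ has a neighbor near $\rho v$. The distance between these two points is close to $\frac12$, which is impossible in a separated set.
\end{proof}

\noindent{\bf 4-B. Charts.} Since $R$ generates $\Lambda$, there is $K_0$ such that every $v\in\Lambda$ is joined to $0$ by a path of at most $K_0|v|$ edges. Put $K=2K_0+5$. For $x\in X$ and $t\ge2$ define
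$$m_t(x):=\#\{\mbox{nonregular points in }B(x,Kt)\}+\sum s(b)^2,$$
where the sum is over the bonds with an endpoint in $B(x,Kt)$. A ball of radius $Kt$ contains $O(t^n)$ points of $X$. Hence
$$\sum_{x\in X}m_t(x)\le Ct^n(S+D).\eqno(4.1)$$
Fix $c_1=\min(\gamma/10,\,1/100)$.

\begin{lemma}
There is $c_0\in(0,1)$ with the following property. If $m_t(x)\le c_0t^{-6}$, then there is an injective map $\phi:\Lambda\cap B(t)\to X$ with $\phi(0)=x$ and
$$|\phi(v)-x-\rho A_xv|\le Ct^2\sqrt{m_t(x)}\le c_1/t.$$
It takes edges to bonds, and its image contains $X\cap B(x,t/2)$.
\end{lemma}

We call $\phi$ a {\it chart of radius $t$} at $x$.

\begin{proof}
All points in $B(x,Kt)$ are regular, and the bonds there have strain at most $\sigma:=\sqrt{m_t(x)}$ in absolute value. Let $0=v_0,\ldots,v_j=v$ be a path with $j\le K_0t$. We construct interior points $x=y_0,\ldots,y_j$ such that
$$d(A_{y_i},A_x)\le Ci\sigma,\qquad|y_i-x-\rho A_xv_i|\le Ci^2\sigma.$$
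Given $y_i$, Lemma 2 and the first inequality provide a neighbor $y_{i+1}$ within $O((i+1)\sigma)$ of $y_i+\rho A_x(v_{i+1}-v_i)$. For small $c_0$ its star lies in $B(x,Kt)$, so it is interior. By Lemma 4 the distance $d(A_{y_i},A_x)$ grows by $O(\sigma)$ in this step. Summing the errors proves both inequalities.

Put $\phi(v)=y_j$, and choose $c_0$ so that $Ct^2\sigma\le c_1/t$. Then $\phi$ is injective, and by $(3.2)$ it takes edges to bonds.

Finally, let $y\in X\cap B(x,t/2)$. By (K2) there is $v\in\Lambda\cap B(t)$ with $|y-x-\rho A_xv|\le\rho/\sqrt2$. Then $|y-\phi(v)|<1-\delta$, so $y=\phi(v)$.
\end{proof}

\noindent{\bf 4-C. Weights.} Let $\ell>1$ be the length of a lattice vector, and let $\Lambda_\ell$ be the set of all lattice vectors of this length. We express the first-order change of these lengths through the changes of the edges.

\begin{lemma}
There is a function $w$ on the edges of $\Lambda$, invariant under $\Aut\Lambda$ and supported on edges within $B(K\ell)$, such that for every vector field $f$
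$$\frac1\ell\sum_{v\in\Lambda_\ell}(f(v)-f(0))\cdot v=\sum_aw(a)\,\epsilon_f(a),\qquad\sum_a|w(a)|\le C\ell^{n+2}.\eqno(4.2)$$
Moreover, for every edge $a_0$
$$\sum_{z\in\Lambda}w(a_0-z)=W_\ell:=\frac{2\ell\,|\Lambda_\ell|}{k}.\eqno(4.3)$$
\end{lemma}

\begin{proof}
Let $\sigma$ be the maximum of $|\epsilon_f|$ over the edges within $B(K\ell)$. By Lemma 1, on each set $z+(\{0\}\cup R)$ in this ball $f$ is within $C\sigma$ of an affine map with skew-symmetric linear part $T_z$. For adjacent $z,z'$ the two sets share $n+1$ affinely independent points, by (K3). So $\|T_z-T_{z'}\|\le C\sigma$. Summing along paths gives
$$|f(v)-f(0)-T_0v|\le C\ell^2\sigma\quad\mbox{for }v\in\Lambda_\ell.$$
As $T_0v\cdot v=0$ and $|\Lambda_\ell|\le C\ell^n$, the left side of the identity in $(4.2)$ is at most $C\ell^{n+2}\sigma$ in absolute value. The Hahn--Banach theorem now gives $w$. Averaging over $\Aut\Lambda$ makes it invariant.

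Taking $f(v)=v$, we get $\sum_aw(a)=\ell|\Lambda_\ell|$. The edges fall into $k/2$ parallel classes, which are permuted transitively by $\Aut\Lambda$. This proves $(4.3)$.
\end{proof}

\section{Energy estimates}

\noindent{\bf 5-A. Proof of Lemma A.}
\begin{proof}
Let $M$ be the largest number of points of $X$ in a closed ball of diameter $1-\delta$. If $M\le1$, then $X$ is separated. Otherwise take $M$ such points. By (V1) their mutual energy is at least $M^2/(4\delta)$.

By (V1) and (V2), $V(r)\ge-C(1+r)^{-p}$. By the choice of $M$, at most $CM(1+j)^{n-1}$ points of $X$ lie at a distance between $j$ and $j+1$ from any given point. So the energy between the $M$ points and the remaining ones is at least $-CM^2$.

Deleting the $M$ points thus lowers the energy by at least $M^2(1/(4\delta)-C)\ge M$. Repeat this until the set is separated.
\end{proof}

\noindent{\bf 5-B. The scale of the lattice.} For $|r-1|\le\delta$ put
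$$U(r):=\frac1k\sum_{v\in\Lambda,\;|v|>1}V(r|v|).$$
By (V2), $|U|+|U'|+|U''|\le C\delta\eta$. The energy per point of $r\Lambda$ is $\frac k2(V(r)+U(r))$.

\begin{lemma}
There is $\rho$ with $|\rho-1|\le\delta$ and $V(\rho)\le-0.9$ such that, with $\tau=U'(\rho)$,
$$V(r)\ge V(\rho)-\tau(r-\rho)+\tfrac12(r-\rho)^2\quad\mbox{for }|r-1|\le\delta.\eqno(5.1)$$
For a sharp well $\rho=1$, and $\frac12|r-1|$ may be added to the right side.
\end{lemma}

\begin{proof}
For a sharp well this follows at once from $|\tau|\le C\delta\eta$.

Let the well be smooth. On $[1-\eta,1+\eta]$ we have $(V+U)''\ge\frac12$, and $(V+U)'(1)=O(\delta\eta)$. So $V+U$ has a critical point $\rho=1+O(\delta\eta)$ inside this interval, and $V'(\rho)=-\tau$. Since $V''\ge1$, inequality $(5.1)$ holds on the interval. Convexity also gives
$$V(\rho)+1\le V'(\rho)(\rho-1)\le C\delta^2\eta^2.$$
If $\eta\le|r-1|\le\delta$, then by (V3)
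$$V(r)-V(\rho)+\tau(r-\rho)\ge(1-C\delta)(r-1)^2\ge\tfrac12(r-\rho)^2.$$
\end{proof}

From now on $\rho$ is this number. Note that $e=\frac k2(V(\rho)+U(\rho))<0$.

\medskip

\noindent{\bf 5-C. Long-range interactions.} Let $1<\ell_1<\ell_2<\ldots$ be the lengths of the nonzero vectors of $\Lambda$. Cut $(1+\delta,\infty)$ at the points $\rho(\ell_j+\ell_{j+1})/2$, $j\ge1$, into half-open intervals. Denote by $I_\ell$ the interval containing $\rho\ell$.

Consecutive lengths differ by at most 1, and their squares differ by at least $\frac12$. Therefore $I_\ell\subset[\ell/2,2\ell]$, and $I_\ell$ contains every number within $1/(13\ell)$ of $\rho\ell$. On $I_\ell$ we have
$$|V|+|V'|+|V''|\le C\delta\eta\,\ell^{-p}.\eqno(5.2)$$
For a separated set $X$ of $N$ points and $x\in X$ put
$$F_\ell(x):=\sum_{y\in X,\;|x-y|\in I_\ell}V(|x-y|).$$

\begin{lemma}
For every length $\ell>1$,
$$\Bigl|\sum_{x\in X}F_\ell(x)-N|\Lambda_\ell|V(\rho\ell)-W_\ell V'(\rho\ell)\sum_bs(b)\Bigr|\le C\delta\eta\,\ell^{-3}(S+D).$$
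\end{lemma}

\begin{proof}
Put $t=K\ell$. Call $x$ {\it good} if $m_t(x)\le c_0t^{-6}$. For each good $x$ fix a chart $\phi_x$ of radius $t$. Define $w_x(b)=w(a)$ if the bond $b$ is the image of an edge $a$ under $\phi_x$, where $w$ is given by Lemma 6. In all other cases, including when $x$ is not good, put $w_x(b)=0$.

{\bf (1)} We claim that for every $x\in X$
$$\Bigl|F_\ell(x)-|\Lambda_\ell|V(\rho\ell)-V'(\rho\ell)\sum_bw_x(b)s(b)\Bigr|\le C\delta\eta\,\ell^{n+6-p}\,m_t(x).\eqno(5.3)$$
If $x$ is not good, the left side is $O(\delta\eta\,\ell^{n-p})$ by $(5.2)$, while $m_t(x)\ge c\ell^{-6}$. So $(5.3)$ holds.

Let $x$ be good. By Lemma 5, the points at a distance in $I_\ell$ from $x$ are exactly the points $\phi_x(v)$ with $v\in\Lambda_\ell$. Write $\phi_x(v)=x+A_x(\rho v+f(v))$. Then $f(0)=0$ and $\|f\|^2\le C\ell^4m_t(x)$, where $\|f\|=\max|f(v)|$. For $v\in\Lambda_\ell$ and for each edge $a$ of the chart,
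$$|\phi_x(v)-x|=\rho\ell+\frac{f(v)\cdot v}{\ell}+O(\|f\|^2),\qquad s(\phi_x(a))=\epsilon_f(a)+O(\|f\|^2).$$
Now $(5.3)$ follows from Taylor's formula, $(5.2)$ and $(4.2)$.

{\bf (2)} For a bond $b$ put $W(b)=\sum_xw_x(b)$, and fix an endpoint $y$ of $b$. Only points $x\in B(y,2t)$ contribute to this sum. We claim that
$$m_{8t}(y)\le c_0(8t)^{-6}\quad\Longrightarrow\quad W(b)=W_\ell.\eqno(5.4)$$

Let $\psi$ be a chart of radius $8t$ at $y$. Then $b=\psi(a_0)$ for an edge $a_0$. Every $x\in X\cap B(y,2t)$ is good, since $m_t(x)\le m_{8t}(y)$. The image of $\phi_x$ lies in $B(y,4t)$, and hence in the image of $\psi$.

The map $\psi^{-1}\phi_x$ changes distances by at most $4c_1/(\rho t)$. So it changes squared distances by less than $\frac12$, and by (K2) it preserves them. It is therefore the restriction of an isometry $v\mapsto z+gv$, where $z=\psi^{-1}(x)$. We have $gR=R$, so $g\in\Aut\Lambda$. The invariance of $w$ gives $w_x(b)=w(a_0-z)$.

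Different points $x$ give different $z$, and every $z\in\Lambda\cap B(t)$ occurs. Thus $(5.4)$ follows from $(4.3)$.

{\bf (3)} In any case $|W(b)-W_\ell|\le C\ell^{2n+2}$, by $(4.2)$. If the hypothesis of $(5.4)$ fails, then
$$|s(b)|\le\sqrt{m_{8t}(y)}\le C\ell^3m_{8t}(y).$$
Each point is an endpoint of at most $k$ bonds, so $(4.1)$ yields
$$\sum_b|W(b)-W_\ell|\,|s(b)|\le C\ell^{3n+5}(S+D).$$
Sum $(5.3)$ over $x$, and apply $(4.1)$, $(5.2)$ and the last inequality. Since $2n+6\le3n+5=p-3$, the lemma follows.
\end{proof}

\noindent{\bf 5-D. Proof of Lemma B.}
\begin{proof}
The bound on $D$ is Lemma 3. No point has more than $k$ neighbors, so $X$ has at most $(kN-D)/2$ bonds. By Lemma 7 their energy is at least
$$\frac k2NV(\rho)+0.45\,D-\tau\sum_bs(b)+\frac S2.\eqno(5.5)$$

The energy of all other pairs is $\frac12\sum_\ell\sum_xF_\ell(x)$. The series $\sum\ell^{-3}$ converges because $\ell^2\in\frac12{\bf Z}$. Also
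$$\frac12\sum_\ell|\Lambda_\ell|V(\rho\ell)=\frac k2U(\rho),\qquad\frac12\sum_\ell W_\ell V'(\rho\ell)=U'(\rho)=\tau.$$
So by Lemma 8 this energy is at least
$$\frac k2NU(\rho)+\tau\sum_bs(b)-C\delta\eta(S+D).\eqno(5.6)$$

When we add $(5.5)$ and $(5.6)$, the terms linear in the strain cancel. For small $\delta$ we get $E(X)\ge eN+(S+D)/4$. For a sharp well, Lemma 7 contributes the additional term $\frac12\sum_b|s(b)|$ to $(5.5)$.
\end{proof}

\section{The structure of minimizers}

\noindent{\bf 6-A. Periodic configurations.}
\begin{proof}[Proof of $(ii)$.]
Let $Y$ be periodic with energy per point at most $e$. Apply Lemmas A and B to $X=Y\cap B(t)$. As $t\to\infty$, we obtain
$$|X\setminus X'|+S(X')+D(X')=o(|X|).$$
By periodicity, a pair at distance at most $1-\delta$ would recur with positive density. So $Y$ is separated and $X'=X$. For the same reason every point of $Y$ is regular and every bond has length $\rho$.

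Fix $x\in Y$. Lemma 5, applied to large finite pieces of $Y$, gives charts of every radius at $x$ with no error. Hence $Y=x+\rho A_x\Lambda$. The energy per point of this set is $e$.
\end{proof}

\noindent{\bf 6-B. Local order.} Let $X$ be a ground state of $N$ points, and take $X'$ from Lemma A. Adding points far away shows that $E(N)\le E(X')$. If $X'\ne X$, then $E(X)\ge E(N)+1$, a contradiction. So $X$ is separated. Lemma B and part $(i)$ give
$$S+D\le CN^{1-1/n},\quad\mbox{and for a sharp well}\quad\sum_b|s(b)|\le CN^{1-1/n}.\eqno(6.1)$$

\begin{proof}[Proof of $(iii)$.]
Put $t=2r+4$. Choose $\theta=\theta(r,\varepsilon)\in(0,c_0t^{-6}]$ so that the error $Ct^2\sqrt\theta$ in Lemma 5 is at most $\varepsilon$. If $m_t(x)\le\theta$, we may take $\Lambda_x=x+\rho A_x\Lambda$. By $(4.1)$ and $(6.1)$, at most $Ct^n\theta^{-1}N^{1-1/n}$ points have $m_t(x)>\theta$.
\end{proof}

\noindent{\bf 6-C. Macroscopic grains.}
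\begin{proof}[Proof of $(iv)$.]
Let $Y$ be the set of interior points of $X$ for which the bound $C\sigma(x)$ in Lemma 2 is at most $\varepsilon/2$. By $(6.1)$,
$$|X\setminus Y|\le C(\varepsilon)N^{1-1/n}.$$
By Lemma 4 and the second part of $(6.1)$, the sum of $d(A_x,A_y)$ over the bonds $xy$ within $Y$ is at most $CN^{1-1/n}$.

Choose $B_1,\ldots,B_J\in O(n)$, with $J=J(\varepsilon)$, so that every orthogonal matrix is within $\varepsilon/4$ of one of them. For $\theta\in(\varepsilon/4,\varepsilon/2)$, cut a bond $xy$ within $Y$ if, for some $j$, exactly one of the numbers $d(A_x,B_j)$ and $d(A_y,B_j)$ is less than $\theta$. For uniformly random $\theta$ this has probability at most $4J\,d(A_x,A_y)/\varepsilon$. So for some $\theta$ at most $C(\varepsilon)N^{1-1/n}$ bonds are cut.

Consider the connected components $Z$ of the graph on $Y$ formed by the remaining bonds. For each $Z$ there is $j$ with $d(A_x,B_j)<\theta$ for all $x\in Z$. By Lemma 2, the neighbors of every $x\in Z$ are within $\varepsilon$ of $x+B_jR$. We put $A_Z=B_j$.

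Apply Lemma 3 to the separated set $Z$. At least $c|Z|^{1-1/n}$ of its points have a neighbor outside $Z$. Each such point is an endpoint of a cut bond or a neighbor of a point of $X\setminus Y$. Therefore
$$\sum_Z|Z|^{1-1/n}\le C(\varepsilon)N^{1-1/n}.$$
It follows that the components with $|Z|<\kappa N$ contain at most $C(\varepsilon)\kappa^{1/n}N$ points in total. Choose $\kappa$ so that this is at most $\varepsilon N/2$. For large $N$ we also have $|X\setminus Y|\le\varepsilon N/2$, and the proof is complete.
\end{proof}

\section{Concluding remarks}

The only deep input is (K1). For $n=4$ it combines Musin's theorem with the computer-assisted uniqueness theorem of \cite{LLM}. The rest of the proof uses no computation. An explicit $\delta_0$ would require a quantitative form of (K1).

The argument also explains why the packing problem is harder. A missing bond costs a fixed amount of energy, and this pays for everything that happens near a nonregular point. For density no such inequality is known in four dimensions.

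Part $(iv)$ allows several grains. We do not know whether a large ground state is essentially a single crystal, or whether $(E(N)-eN)/N^{1-1/n}$ has a limit. It would also be interesting to prove $(iv)$ for smooth wells.

\end{document}
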